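# Wild orbital integrals on GL(n) and the eigenvalues of a random p-adic matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit formula for the parahoric orbital integrals of every regular semisimple element of $\mathfrak{gl}_n$ over every nonarchimedean local field, with no tameness hypothesis. It determines all Shalika germs over $p$-adic fields and answers a question of Kivinen and Tsai. We deduce that the probability that a random $p$-adic matrix has a given splitting type is a single rational function of $p$, valid at all primes and invariant under $p\mapsto1/p$. This symmetry and its counterpart for random polynomials are two specializations of one identity of symmetric functions.

## 1. Introduction

Let $F$ be a nonarchimedean local field with integers $\mathcal O$, uniformizer $\pi$ and residue field $k=\mathbb F_q$. Put $z=1/q$, and write $\dim T=\log_q|T|$ for a finite module $T$. Let $\Lambda$ be the ring of symmetric functions in $X_1,X_2,\dots$ over $\mathbb Q$, with its usual elements $h_r,e_r,p_r$ [M].

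### 1.1. Previous work

Caruso [C] studied how the roots of a random $p$-adic polynomial are distributed among the extensions of $F$, and called the observed symmetry $q\leftrightarrow1/q$ mysterious. Bhargava, Cremona, Fisher and Gajović [BCFG] conjectured that all splitting-type densities are rational in $q$ and have this symmetry. For tame types, rationality is proved in [DD, Y] and symmetry in [GWY]. The current version of [GWY] reports a companion proof for all primes, specific to polynomials. For other families, [GWY] gives a form of the symmetry at almost all primes, but not rationality.

Eigenvalues of random matrices are the conjectural model for zeros of $p$-adic $L$-functions [EJV, KSV]. Shen and Van Peski [SV] extended Caruso's method to them. Their joint density contains an orbital integral, which they evaluate for quadratic extensions.

For tamely ramified elements of $\mathfrak{gl}_n$, these integrals are governed by a recursion of Waldspurger [W], which Kivinen and Tsai [KT] turned into a closed formula. Formulas for $n\le3$ appear in [CKL]. The recursion breaks down under wild ramification. Kivinen and Tsai ask whether a finite algorithm computes the Shalika germs of an arbitrarily ramified element from discrete invariants [KT, §1.1].

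### 1.2. Orbital integrals

Let $\gamma\in M_n(\mathcal O)$ have squarefree characteristic polynomial $f$. Put $R=\mathcal O[\gamma]$, $E=F[\gamma]$ and $\delta=\dim\mathcal O_E/R$. For a finite module $T$, set
$$H(T)=\sum X_1^{\dim T_0/T_1}X_2^{\dim T_1/T_2}\cdots,$$
summed over chains of submodules $T=T_0\supseteq T_1\supseteq\cdots$ that end in $0$. Define
$$\Phi(f)=z^{\delta}\sum_M H(M/\pi M),\tag{1}$$
where $M$ runs over the $R$-submodules of $\mathcal O_E$ with $\mathcal O_EM=\mathcal O_E$. The sum is finite, since each $M$ contains the conductor. It lies in $\Lambda$, since the Hall algebra of a discrete valuation ring is commutative [M, Ch. II].

For $A\in M_n(\mathcal O)$, write $H(A)$ for the value of $H$ on $k^n$ with the operator $A\bmod\pi$. Extend this function by zero to $M_n(F)$. Its orbital integral at $\gamma$ is $q^\delta\Phi(f)$, when $GL_n(\mathcal O)$ and $\mathcal O_E^\times$ have volume $1$. The coefficients of $q^\delta\Phi(f)$ are thus the normalized orbital integrals of the parahoric Lie algebras. The coefficient of $X_1^n$ is that of $M_n(\mathcal O)$.

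**The operators.** Let $\mu=a/b\ge0$ be in lowest terms, and put
$$\Delta_{\mu,r}=\sum_{i=0}^{br-1}\lfloor i\mu\rfloor=\tfrac12(abr^2-ar-br+r).$$
For an integer sequence $\lambda$, put $|\lambda|=\sum\lambda_i$ and $h^\lambda=\prod_jh_{\#\{i:\lambda_i=j\}}$. Define a $\mathbb Q[z]$-algebra endomorphism of $\Lambda[z]$ by
$$\varphi_\mu(h_r)=\sum_{\substack{0=\lambda_0\le\dots\le\lambda_{br-1}\\ \lambda_i\le i\mu}}z^{\Delta_{\mu,r}-|\lambda|}\,h^\lambda .\tag{2}$$
Up to normalization these are the operators of [KT]. Let $\psi_d$ be the substitution $X_i\mapsto X_i^d$, $z\mapsto z^d$. In compositions, $z$ is an indeterminate that is set to $1/q$ at the end.

**The invariants.** Suppose $E$ is a field, with normalized valuation $v$. Start with $u=\gamma$, $y=\pi$, $k'=k$, and alternate the following steps, which are a form of the Newton–MacLane algorithm.

1. Let $P$ be the minimal polynomial over $k'$ of the residue class $\bar u$. Record $d=\deg P$. Put $x=P(u)$, using Teichmüller lifts of the coefficients, and replace $k'$ by $k'(\bar u)$. Stop if $v(y)=1$ and $k'$ is the residue field of $E$.
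2. Record $\mu=v(x)/v(y)=a/b$. Choose integers with $aa'+bb'=1$, and replace $(u,y)$ by $(x^b/y^a,\ x^{a'}y^{b'})$.

**Theorem A.** *Let $F$ be any nonarchimedean local field. Then $\Phi(f)$ is the product of the values of $\Phi$ on the irreducible factors of $f$. If $f$ is irreducible, the procedure stops with a finite record $d_0,\mu_1,d_1,\dots,\mu_l,d_l$, and*
$$\Phi(f)=\psi_{d_0}\varphi_{\mu_1}\psi_{d_1}\cdots\varphi_{\mu_l}\psi_{d_l}(h_1).$$

For example, $f=(x^2-8)^2-32x$ is wildly ramified over $\mathbb Q_2$, and $\Phi(f)=\varphi_{3/2}\varphi_{1/2}(h_1)$. The orbital integral of $M_4(\mathbb Z_2)$ is
$$q^8+3q^7+4q^6+4q^5+4q^4+3q^3+2q^2+q+1=1123.$$

For a partition $\lambda$ of $n$, let $\mathfrak n_\lambda$ be the strictly block upper triangular matrices with block sizes $\lambda_i$. By [H], the nilpotent orbital integrals are
$$I_\lambda(\phi)=\int_{GL_n(\mathcal O)}\int_{\mathfrak n_\lambda(F)}\phi(gNg^{-1})\,dN\,dg,\qquad \operatorname{vol}\mathfrak n_\lambda(\mathcal O)=1.$$
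The Shalika germs are defined by the expansion $O_\gamma(\phi)=\sum_\lambda\Gamma_\lambda(\gamma)I_\lambda(\phi)$ of orbital integrals near $0$. Let $H_m$ be the value of $H$ on the $m\times m$ zero matrix.

**Corollary.** *Let $\operatorname{char}F=0$. For every regular semisimple $\gamma$ near $0$, the germs $\Gamma_\lambda(\gamma)$ are the coordinates of $q^\delta\Phi(f)$ in the basis $\prod_iH_{\lambda_i}$.*

### 1.3. Random matrices and polynomials

The splitting type $\sigma=\{(e_i,d_i)\}$ lists the ramification indices and residue degrees of the factors of $E$. Put
$$\kappa=\sum(e_i-1)d_i,\qquad \epsilon=\prod(1-z^{d_i}).$$
For $\sigma$ of degree $n$ and $0\le t\le1$, consider the expectation of $1_\sigma t^\delta$ in four Haar models:

- $m_\sigma$, for a matrix in $M_n(\mathcal O)$;
- $\alpha_\sigma$, for a monic polynomial of degree $n$;
- $\beta_\sigma$, for such a polynomial congruent to $x^n$ modulo $\pi$;
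- $\rho_\sigma$, for a primitive binary form of degree $n$, with $R$ the ring of its zero scheme in $\mathbb P^1_{\mathcal O}$.

**Theorem B.** *Each of these expectations is a rational function of $(q,t)$ that depends only on $\sigma$ and is valid for every $F$. The functions are computed by the recursion (9) below, and*
$$m_\sigma(q^{-1},t^{-1})=t^{\kappa+\binom n2}m_\sigma(q,t),$$
$$\beta_\sigma(q^{-1},t^{-1})=t^{\kappa}\alpha_\sigma(q,t),\qquad \rho_\sigma(q^{-1},t^{-1})=t^{\kappa}\rho_\sigma(q,t).$$

For example, over every $F$, including $\mathbb Q_3$, a random $3\times3$ matrix generates a totally ramified cubic field with probability
$$\frac{z^2(1-z)(1-z^2)(1-z^3)(1+z^2+z^3+z^6+z^7+z^9)}{(1-z^5)(1-z^6)(1-z^8)}.$$

### 1.4. What is new

The main new results are Theorem A and its corollary for wildly ramified elements over $p$-adic fields, and Theorem B for matrices. The polynomial statements at $t=1$ are the conjecture of [BCFG], for which I claim only a new proof. Their refinement by the index $\delta$ at all primes is new to my knowledge.

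A recent preprint of Oblomkov [O] treats cabling and equisingularity for lattice counts on plane curve singularities over a field. I have not compared it with this paper in detail, and I claim no priority for Theorem A in equal characteristic.

The method regards $R$ as a curve on a regular arithmetic surface and blows up the surface. This replaces descent to intermediate fields, which need not exist in the wild case. The key point, Lemma 3, is that lattices with a prescribed blow-up have no deformation obstructions.

## 2. Curves and their branches

A *surface germ* $(S,y)$ consists of a complete two-dimensional regular local ring $S$, with residue field finite over $k$, and a member $y$ of a regular system of parameters. The ring $S$ need not contain a field.

A *curve* $(R,y)$ is a finite product of rings $S/f$, with $f$ squarefree and prime to $y$. Then $E=R[1/y]$ is a product of local fields, one for each branch, and $\mathcal O_E$ is finite over $R$. Define $\delta(R)$ and $\Phi(R,y)$ as in (1), with $y$ in place of $\pi$. Completing $\mathcal O[x]$ at its closed points shows that $(\mathcal O[\gamma],\pi)$ is a curve.

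A *lattice* is a compact open $R$-submodule of $E$. Fix a number $\ell$ of variables. A *chain* is a decreasing sequence of lattices $(M^j)_{j\in\mathbb Z}$ with $M^{j+\ell}=yM^j$. Its weight is $\prod_{j=1}^\ell X_j^{\dim M^{j-1}/M^j}$. Thus $q^\delta\Phi$ is the weighted count of chains, modulo the group generated by one uniformizer of each factor of $E$.

The following lemma is parabolic descent in this setting.

**Lemma 1.** *$\Phi(R,y)$ is the product of its values on the branches of $R$.*

*Proof.* Multiplicativity for products of rings is clear. So let $R=S/f_1f_2$ and $E=E_1\times E_2$. We have $\delta=\delta_1+\delta_2+\dim S/(f_1,f_2)$. It therefore suffices to show that exactly $|S/(f_1,f_2)|$ chains have a given intersection $M_1^\bullet$ with $E_1$ and a given image $M_2^\bullet$ in $E_2$. These chains are the graphs of the morphisms $M_2^\bullet\to E_1/M_1^\bullet$.

Choose elements $m_i\in M_2^{j(i)}$, with $1\le i\le N$ and $0\le j(i)<\ell$, such that those with $j(i)=j$ generate $M_2^j/M_2^{j+1}$. They define a surjection onto $M_2^\bullet$ from the free chain
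$$\mathcal F^j=\bigoplus_{j(i)\ge j}S\ \oplus\bigoplus_{j(i)<j}yS\qquad(0\le j\le\ell).$$
Let $K^\bullet$ be the kernel. Then $K^j/K^{j+1}$ has finite index in $\mathcal F^j/\mathcal F^{j+1}$, so it is free of the same rank over the discrete valuation ring $S/y$. Lifting bases gives $K^\bullet\cong\mathcal F^\bullet$, by completeness.

Hence $M_2^\bullet$ is the cokernel of an endomorphism $\xi$ of $\mathcal F^\bullet$. Localizing at height one primes shows that $\det\xi$ is $f_2$ times a unit. The morphisms we want form the kernel of the transpose of $\xi$ on $\bigoplus_iE_1/M_1^{j(i)}$. This transpose is an automorphism of $E_1^N$, so the kernel has order $|\det\xi|_{E_1}^{-1}=|S/(f_1,f_2)|$. ∎

## 3. One blow-up

Let $(S,y)$ have residue field $k$, and complete $y$ to parameters $x,y$. Every $f\in S$ has a unique expansion $\sum[c_{ij}]x^iy^j$ with Teichmüller digits, and hence a Newton polygon. The edges correspond to the values $v(x)/v(y)$ on the branches, which we call *slopes*.

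Suppose that all branches of $R=S/f$ have the same finite slope $\mu=a/b>0$. Put $u=x^b/y^a$ and $y'=x^{a'}y^{b'}$, where $aa'+bb'=1$. Then
$$x=y'^{\,a}u^{b'},\qquad y=y'^{\,b}u^{-a'}.\tag{3}$$
By Euclid's algorithm, $S'=S[y',u^{\pm1}]$ is the ring of an open set in an iterated point blow-up of $\operatorname{Spec}S$, and $S'/y'=k[u^{\pm1}]$. Completing at a closed point $P$ of this $\mathbb G_m$ gives a surface germ $(S_P,y')$.

Let the Newton polygon have width $br$ and height $ar$. Then $f=y'^{\,abr}f'$, and $f'\bmod y'$ defines the *edge divisor*, of degree $r$ on $\mathbb G_m$. The strict transform is the curve
$$R'=R[y',u^{\pm1}]=S'/f'=\prod_PS_P/f'\ \subset\mathcal O_E .$$
For the $y'$-adic filtration, $\operatorname{gr}R'$ has basis $x^iy^j$ with $0\le i<br$ and $ai+bj\ge0$. The monomials with $j\ge0$ form a basis of $\operatorname{gr}R$. Therefore
$$\delta(R)=\Delta_{\mu,r}+\delta(R').\tag{4}$$

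**Proposition 2.** *There is a ring endomorphism $\tilde\varphi_\mu$ of $\Lambda$, depending only on $q$ and $\mu$, such that for every such $R$ and every $R'$-lattice $L$,*
$$\sum_{M:\,R'M=L}H(M/yM)=q^{\Delta_{\mu,r}}\,\tilde\varphi_\mu\big(H(L/y'L)\big).\tag{5}$$
*Consequently $\Phi(R,y)=\tilde\varphi_\mu\Phi(R',y')$.*

The consequence follows from (4) by summing (5) over $L$. The rest of this section proves the proposition.

### 3.1. Graded chains

Let $V$ be a finite $k$-vector space with an automorphism $u$. Put $\mathcal V=V[y'^{\pm1}]$, graded by powers of $y'$. By (3), $x$ and $y$ act invertibly on $\mathcal V$, with degrees $a$ and $b$.

A *graded chain* $N$ is a decreasing sequence of graded $k[x,y]$-submodules $N^j\subset\mathcal V$ such that
$$N^{j+\ell}=yN^j,\qquad N^0_i=0\ \ (i<0),\qquad N^0_i=\mathcal V_i\ \ (i\gg0).$$
Its *type* is the function $(i,j)\mapsto\dim N^j_i$. It is *generating* if $N^0_0$ generates $V$ under $u$.

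For given $\dim V=r$, generating chains have finitely many types. Indeed, for $i$ large in terms of $a,b,r$, the monomials of degree $i$ in $x,y$ involve $r$ consecutive powers of $u$, which forces $N_i^0=\mathcal V_i$.

A *periodic system* is a family of graded $k[x]$-modules $\mathcal X^j$, with maps $\mathcal X^{j+1}\to\mathcal X^j$ and compatible isomorphisms $y:\mathcal X^j\to\mathcal X^{j+\ell}$ of degree $b$. Both $N$ and $\mathcal V/N$ are periodic systems.

Given graded chains $N\subset\mathcal V$ and $N'\subset\mathcal V'$, put
$$\mathfrak g=\operatorname{Hom}_{k[y^{\pm1}]}(\mathcal V,\mathcal V'),\qquad \mathfrak p=\{\phi:\phi N^j\subset N'^j\text{ for all }j\},\qquad \chi_d=\dim(\mathfrak g/\mathfrak p)_d .$$

**Lemma 3.** *The number $\chi_d$ depends only on $d$ and the two types, and vanishes for large $d$. If $N'$ is generating and $d\ge0$, then every exact sequence of periodic systems*
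$$0\to(\mathcal V'/N'^j)_{i+d}\to\mathcal X^j_i\to N^j_i\to0$$
*has exactly $q^{\chi_d-\chi_{d+a}}$ splittings.*

*Proof.* First forget $x$. Lifts of homogeneous bases of the spaces $N^j/N^{j+1}$, for $0\le j<\ell$, then generate the system $N$ freely. So the morphisms $N\to\mathcal V'/N'$ form the space $\mathfrak g/\mathfrak p$. This is a direct sum of shifted copies of the modules $\mathcal V'/N'^j$, one for each generator, which proves the first assertion.

It also follows that the splittings which ignore $x$ form a torsor under $(\mathfrak g/\mathfrak p)_d$. The commutator of $x$ with such a splitting lies in $(\mathfrak g/\mathfrak p)_{d+a}$. It suffices to prove that
$$[x,\cdot\,]:(\mathfrak g/\mathfrak p)_d\to(\mathfrak g/\mathfrak p)_{d+a}$$
is surjective.

Use the perfect pairing given by the constant term of the trace over $k[y^{\pm1}]$. A functional on the cokernel is a $k[y^{\pm1}]$-linear map $\zeta:\mathcal V'\to\mathcal V$ of degree $-d-a$ that commutes with $x$ and is orthogonal to $\mathfrak p$. Since $\mathfrak p\supset y\operatorname{Hom}_{k[y]}(N^0,N'^0)$, we have $\zeta N'^0\subset N^0$. Its degree is negative, so $\zeta$ kills $N'^0_0$. This space generates $\mathcal V'$ over $k[x^{\pm1},y^{\pm1}]$. Hence $\zeta=0$. ∎

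### 3.2. Lifting graded chains

The successive approximation below is modelled on [GKM]. The generating condition takes the place of their regular semisimplicity hypothesis on the leading term.

Filter $E$ by $L_i=y'^{\,i}L$. Then $\operatorname{gr}E=\mathcal V$, where $V=L/y'L$ has dimension $r$. By Nakayama's lemma, a chain satisfies $R'M^0=L$ exactly when $\operatorname{gr}M^\bullet$ is a generating graded chain.

We claim that each generating $N$ arises from exactly $q^{\chi_1+\dots+\chi_a}$ chains, where $\chi_d$ is computed with $N'=N$.

For $d\ge1$, a *$d$-lift* is a family of $S$-modules $L_{i+d}\subset Q^j_i\subset L_i$, with image $N_i^j$ in $\mathcal V_i$, such that
$$Q^j_i\cap L_{i+1}=Q^j_{i+1}+L_{i+d},\quad Q^{j+1}_i\subset Q^j_i,\quad xQ^j_i\subset Q^j_{i+a},\quad yQ^j_i=Q^{j+\ell}_{i+b}.$$
There is exactly one $1$-lift. A chain with associated graded $N$ gives the $d$-lift $Q_i^j=(M^j\cap L_i)+L_{i+d}$.

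For large $d$, every $d$-lift arises in this way from a unique chain. Indeed, for $0\le j\le\ell$ we have $Q^j_i=L_i$ beyond a bound on $i$ that depends only on $N$. The first relation then recovers every $Q_i^j$ from $M^j=Q_0^j$.

Given a $d$-lift, put $\mathcal X_i^j=Q_i^j/Q_{i+1}^j$. These are $k$-vector spaces, because $x$ and $y$ generate the maximal ideal of $S$. Iterating the first relation gives
$$Q^j_{i+1}\cap L_{i+d}=Q^j_{i+d}+L_{i+d+1}.$$
So the kernel of $\mathcal X_i^j\to N_i^j$ is $(\mathcal V/N^j)_{i+d}$, and we have a sequence as in Lemma 3.

A $(d+1)$-lift $\tilde Q$ refines $Q$ if $\tilde Q_i^j+L_{i+d}=Q_i^j$. In that case $\tilde Q_i^j\cap L_{i+1}=Q^j_{i+1}$, so the subspaces $\tilde Q_i^j/Q^j_{i+1}$ split the sequence. Conversely, the inverse images of a splitting form a refinement. By Lemma 3, the number of chains is
$$\prod_{d\ge1}q^{\chi_d-\chi_{d+a}}=q^{\chi_1+\dots+\chi_a},$$
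as claimed.

### 3.3. Linearity

Let $Z_\nu(u)$ count the graded chains of type $\nu$, and let $Z^\circ_\nu(u)$ count the generating ones. Let $\mathcal U_r$ be the span of the permutation characters of $GL_r(k)$ on partial flags. These characters are the coefficients of $H(V)$, viewed as functions of $u$.

By Steinberg's theorem [St], $\mathcal U_r$ contains every irreducible constituent of these characters. The spaces $\mathcal U_r$ are also closed under parabolic induction. We show that $Z_\nu^\circ\in\mathcal U_r$.

Since $\gcd(a,b)=1$, a graded chain is equivalent to the filtrations $\mathcal F_c^j=x^{-c}N^j_{ca}$ of $V$, for $0\le c\le b$. They are subject to
$$\mathcal F^j_c\subset\mathcal F^j_{c+1},\qquad \mathcal F_b^j=u^{-1}\mathcal F_0^{\,j-a\ell}.$$
Summing over the intermediate filtrations gives $Z_\nu(u)=\sum_{\mathcal F}K(\mathcal F,u^{-1}\mathcal F)$, where $K$ is an invariant kernel on a partial flag variety. This is the trace of $u$ composed with an intertwiner of the permutation representation. Hence $Z_\nu\in\mathcal U_r$.

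Now let $N$ be any graded chain, and let $V'$ be the $u$-submodule generated by $N_0^0$. Then $N'=N\cap\mathcal V'$ is generating, and the image $N''$ of $N$ in $\mathcal V/\mathcal V'$ has $N''^0_0=0$. Conversely, given such $V',N',N''$, the chains inducing them are the splittings of an extension of $N''$ by $\mathcal V'/N'$. Lemma 3 with $d=0$ gives
$$Z_\nu(u)=\sum_{\substack{\nu'+\nu''=\nu\\ \nu''(0,0)=0}}q^{\chi_0-\chi_a}\sum_{uV'=V'}Z^\circ_{\nu'}(u|_{V'})\,Z_{\nu''}(u|_{V/V'}).$$
The term $V'=V$ is $Z_\nu^\circ(u)$, and each inner sum is a parabolic induction. Induction on $r$ proves $Z_\nu^\circ\in\mathcal U_r$.

Take $\ell=br$. Together with §3.2, this proves (5) for a linear map $\tilde\varphi_\mu$ from symmetric functions of degree $r$ to polynomials in $\ell$ variables. The map depends only on $q,\mu,r$.

It remains to show that its values are symmetric and that it is multiplicative. For each $d$, choose $f_d$ of slope $\mu$ whose edge divisor is a single closed point of degree $d$. Its strict transform is a discrete valuation ring with uniformizer $y'$, so it has $\Phi=p_d$. Adding high powers of $y$ gives infinitely many distinct branches of this kind. Apply Lemma 1 to a union of such branches and to its strict transform. We get
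$$\tilde\varphi_\mu(p_{d_1}\cdots p_{d_j})=\prod_i\tilde\varphi_\mu(p_{d_i})\in\Lambda.$$
This proves Proposition 2. ∎

## 4. Identification of the operator

Put $C_n=\prod_{i=1}^n(1-z^i)$, and let $f_A$ be the characteristic polynomial of $A$. The next lemma is a form of the Weyl integration formula; compare [SV]. With Theorem A, it makes the joint eigenvalue density explicit.

**Lemma 4.** *For bounded measurable $\phi$ on the monic polynomials of degree $n$ over $\mathcal O$,*
$$C_n^{-1}\int_{M_n(\mathcal O)}\phi(f_A)H(A)\,dA=\int\phi(f)\frac{\Phi(f)}{\epsilon(f)}\,df .$$

*Proof.* A matrix $A$ with a cyclic vector $v$ is equivalent to the pair consisting of $f_A$ and $g=(v,Av,\dots,A^{n-1}v)\in GL_n$. This is an isomorphism of schemes over $\mathbb Z$, so its Jacobian is a power of $\det g$ up to sign. Equivariance gives $dA\,dv=|\det g|\,d^\times g\,df$, where $d^\times g$ gives $GL_n(\mathcal O)$ volume $C_n$.

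View $g$ as a map from $E=F[x]/f$ to $F^n$, and put $M=g^{-1}\mathcal O^n$. Then $A$ is integral exactly when $M$ is an $R$-lattice. Restrict to the pairs with $\mathcal O_EM=\mathcal O_E$. For fixed $A$, the index $[\mathcal O_E:M]$ is then constant, and the allowed vectors $v$ have volume $\epsilon(f)[\mathcal O_E:M]$. Also $|\det g|=z^\delta[\mathcal O_E:M]$. Divide the integrand by the volume of allowed vectors and integrate in both coordinate systems. ∎

**Proposition 5.** *We have $\tilde\varphi_\mu=\varphi_\mu$.*

*Proof.* Since $\tilde\varphi_\mu$ does not depend on $S$, we may take $F=k((y))$ and $S=k[[x,y]]$. For a Newton polygon $\mathcal N$ of width $n$ and height $m$, put
$$J(\mathcal N)=q^{nm}C_n^{-1}\int H(A)\,dA,$$
integrating over the $A\in M_n(\mathcal O)$ for which $f_A$ has polygon $\mathcal N$. On this set, $q^{nm}dA$ is the Haar measure $d^\times A$ of $GL_n(F)$.

*One edge.* For $(n,m)=(br,ar)$, we claim that
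$$J(\mathcal N)=q^{\Delta_{\mu,r}}\tilde\varphi_\mu(h_r).\tag{6}$$
By Burnside's lemma, the average of $H(V)$ over $u\in GL(V)$ is $h_r$. This proves (6) for $\mu=0$, with $\tilde\varphi_0=\mathrm{id}$.

For $\mu>0$, a matrix $A$ and an $A$-stable lattice $M$ determine the sequence $L_i=y'^{\,i}R'M$. It satisfies $yL_i=L_{i+b}$ and $\dim L_i/L_{i+1}=r$. Let $K(M,L_\bullet)$ be the integral of $H(M/yM)\,d^\times A$ over the $A$ that give $L_\bullet$.

The unimodular group $GL_n(F)$ preserves $K$ and is transitive on each of its two arguments. Hence
$$J(\mathcal N)=\frac{\sum_{L_\bullet}K(M,L_\bullet)}{\operatorname{vol}\operatorname{Stab}M}=\frac{\sum_MK(M,L_\bullet)}{\operatorname{vol}\operatorname{Stab}L_\bullet}.$$
The last expression is the average of (5) over the coset $\{A:AL_i=L_{i+a}\text{ for all }i\}$. On this coset, the $b$ maps induced on the graded pieces are independent uniform isomorphisms. Their composite $u$ is therefore uniform in $GL(V)$, and (6) follows.

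*Several edges.* Let the edges $\mathcal N_i$ have widths $n_i$, heights $m_i$ and decreasing slopes. Multiplication of the corresponding monic factors has as Jacobian the product of their resultants, of absolute value $z^{\sum_{i<j}n_im_j}$. Lemmas 1 and 4 give
$$J(\mathcal N)=q^{\sum_{i<j}m_in_j}\prod_iJ(\mathcal N_i).\tag{7}$$

*All polygons.* Let $J_{n,m}$ be the sum of $J(\mathcal N)$ over polygons of width $n$ and height $m$. Fix a periodic chain $M^\bullet$ of $\mathcal O$-lattices of weight $X^\tau$. The coefficient of $X^\tau$ in $J_{n,m}$ counts its subchains of colength $m$ at every index. This is a coefficient of the zeta function studied in [D], and we compute it directly.

The quotients by these subchains are the nilpotent representations of a cyclic quiver that have dimension $m$ at each vertex and are generated by $\tau_j$ marked vectors at vertex $j$. Consider more generally cyclic systems of surjections $k^{\tau_j}\oplus T_{j+1}\to T_j$ with $\dim T_j=m$. Counted with weight $1/|\mathrm{Aut}|$, they number $\prod_j\binom{\tau_j+m}{m}_q$.

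By Fitting's lemma, each system splits uniquely into a nilpotent part generated by its marked vectors and an invertible part with arbitrary marked vectors. The invertible parts of dimension $l$ have weighted count $q^{nl}$. Therefore
$$\sum_{l=0}^mq^{nl}J_{n,m-l}=\sum_\tau X^\tau\prod_j\binom{\tau_j+m}{m}_q=\sum_{0\le\lambda_0\le\dots\le\lambda_{n-1}\le m}q^{|\lambda|}h^\lambda .$$
The last two sums agree because both equal $h_n$ evaluated at the variables $q^iX_j$, $0\le i\le m$. Sorting by $l=\lambda_0$ and inducting on $m$, we obtain
$$J_{n,m}=\sum_{0=\lambda_0\le\dots\le\lambda_{n-1}\le m}q^{|\lambda|}h^\lambda .$$

View $\lambda$ as the lattice path from $(0,0)$ to $(n,m)$ with horizontal steps at heights $\lambda_i$. Cut it at the vertices of its least concave majorant. The pieces are paths as in (2), of decreasing slopes. The factor $h^\lambda$ is multiplicative over the pieces, and $|\lambda|$ is the sum of their contributions plus $\sum_{i<j}m_in_j$.

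So $J_{n,m}$ is given by the same expression in the $\varphi_\mu(h_r)$ as (6) and (7) give in the $\tilde\varphi_\mu(h_r)$. By induction on $n$, the one-edge terms agree. ∎

**Proof of Theorem A.** The product formula is Lemma 1. Consider one branch $S/f$, and let $n$ be the length of $S/(f,y)$. If $n=1$, then $\Phi=h_1$ relative to the residue field of $S$, and this is the stopping condition.

If $n>1$, then $x\ne0$ on the branch, and Propositions 2 and 5 apply. The strict transform passes through one point $P$, of some degree $d$, and $P(u),y'$ are parameters of $S_P$. Passing from its residue field back to the previous one applies $\psi_d$. These are the two steps of the procedure, and the initial completion of $\mathcal O[x]$ contributes $\psi_{d_0}$.

Each round replaces $n$ by $n/(bd)$. If $b=d=1$, it lowers $\delta$, by (4). So the procedure stops. The argument applies equally to any curve. ∎

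**Proof of the Corollary.** Apply the germ expansion to the coefficients of $H$. By Burnside's lemma, $I_\lambda(H)$ is the generating function of the orbits of $1+\mathfrak n_\lambda(k)$ on flags. These orbits are classified by the flags induced on the diagonal blocks. So $I_\lambda(H)=\prod_iH_{\lambda_i}$. These products form a basis, because $H_m=\prod_{i=1}^m(1-q^i)\cdot h_m[X/(1-q)]$. Here the brackets denote the substitution $p_j\mapsto p_j/(1-q^j)$. ∎

## 5. Two identities for the operators

Now treat $z$ and $t$ as indeterminates, and put $s=zt$. Adjoin variables $w_{e,d}$ to record splitting types:
$$\mathcal R=\Lambda\otimes\mathbb Q(z,t)[w_{e,d}:e,d\ge1].$$
Extend $\varphi_{a/b}$ by $w_{e,d}\mapsto w_{be,d}$, and extend $\psi_j$ by $t\mapsto t^j$, $w_{e,d}\mapsto w_{e,jd}$.

We use series $\sum_na_n(W)U^n$ over $\mathcal R$ with the relation $UW=sWU$. The coefficients are rational functions of $W$, expanded at $W=0$ when we form infinite products. The slope of $W^mU^n$ is $m/n$, and products over slopes are taken in decreasing order.

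As in Harder–Narasimhan recursions, a series with $a_0=1$ and nonnegative slopes factors uniquely into series of one slope each, with constant term $1$. This holds in either monotone order, by induction on the degree in $U$. If all its slopes lie in an interval, so do those of its factors.

Let $[Y]$ denote the substitution $p_j\mapsto p_j/(1-z^j)$. Define three ring automorphisms.

- $\nabla$ sends $e_n[Y]$ to $z^{\binom n2}e_n[Y]$ and fixes $z,t,w_{e,d}$.
- $\Theta$ acts as $\nabla$ on $\mathcal R$, fixes $W$, and sends $U$ to $WU$.
- $\iota$ inverts $z,t,W$, and sends $p_j\mapsto-q^jp_j$, $\ w_{e,d}\mapsto-s^dw_{e,d}$, $\ U\mapsto s^{-1}U$.

The map $\iota$ is an involution fixing each $e_n[Y]$. Hence $\iota\Theta\iota=\Theta^{-1}$.

For $\mu=a/b$ put $c_\mu=s^{(a-1)(b-1)/2}W^aU^b$. Direct computation gives
$$c_\mu^r=s^{\Delta_{\mu,r}}W^{ar}U^{br},\qquad \Theta c_\mu=c_{\mu+1},\qquad \iota c_\mu=s^{-1}c_{-\mu}.$$
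For $G=\sum G_rU^r\in\mathcal R[[U]]$, put $G\langle\mu\rangle=\sum\varphi_\mu(G_r)c_\mu^r$. This is multiplicative in $G$.

**Lemma 6.** *We have $\varphi_{\mu+1}=\nabla\varphi_\mu$. If this rule is used to define $\varphi_\mu$ for negative $\mu$, then $\iota\varphi_\mu=\varphi_{-\mu}\iota$. Equivalently,*
$$\Theta(G\langle\mu\rangle)=G\langle\mu+1\rangle,\qquad \iota(G\langle\mu\rangle)=(\iota G)\langle-\mu\rangle.\tag{8}$$

*Proof.* Both operator identities are clear on the $w_{e,d}$. On $\Lambda$ they do not involve $t$, so set $t=1$. Put
$$\omega=qW,\qquad\Omega=\Omega(U)=\sum h_n[Y]U^n,\qquad \mathsf H=\sum q^nh_nU^n=\Omega(qU)/\Omega(U).$$
Note that $\omega\,\Omega(U)=\Omega(qU)\,\omega$. Let $\mathsf P=\prod_{\mu>0}\mathsf H\langle\mu\rangle$.

Encode lattice paths as words, with $qU$ for a horizontal step and $\omega$ for a vertical step. Give each maximal horizontal run of length $j$ the weight $h_j$. A path in (2) contributes $q^rz^{\Delta_{\mu,r}-|\lambda|}h^\lambda c_\mu^r$.

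Remove the initial vertical steps of a word and cut along the concave majorant. This shows that the sum of all words is $(1-\omega)^{-1}\mathsf P\mathsf H$. The same sum is
$$(\mathsf H^{-1}-\omega)^{-1}=\Omega(U)^{-1}(1-\omega)^{-1}\Omega(qU).$$
Hence
$$\mathsf P=(1-\omega)\,\Omega^{-1}(1-\omega)^{-1}\Omega .$$

Put $\mathsf E=\Theta(\Omega^{-1})=\sum(-1)^ne_n[Y]U^n\omega^n$. Then $\Omega^{-1}=\mathsf E+\mathsf K(1-\omega)$, where
$$\mathsf K=\sum_{n\ge1}(-1)^ne_n[Y]U^n(1+\omega+\dots+\omega^{n-1}).$$
It follows that
$$\Theta(\mathsf P)^{-1}\mathsf P=\mathsf E\,\big(1+(1-\omega)\mathsf E^{-1}\mathsf K\big)\,\Omega .$$
All slopes on the right lie in $[0,1]$. The part of slope $1$, including the constant term, is $\mathsf E\,\omega\mathsf E^{-1}\omega^{-1}=\Theta(\mathsf H)$. All slopes of $\Theta(\mathsf P)$ exceed $1$. Unique factorization now gives $\mathsf H\langle\mu+1\rangle=\Theta(\mathsf H\langle\mu\rangle)$ for $\mu\ge0$. This is the first identity.

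Next, $\iota\omega=\omega^{-1}$ and $\iota\Omega=\Omega(qU)$. Hence $\iota\mathsf H=\mathsf H^{-1}$, and the formula for $\mathsf P$ gives $\iota\mathsf P=\mathsf P\mathsf H$. By the first identity,
$$\mathsf P=\Theta(\mathsf P\mathsf H)\,\Xi,\qquad\Xi=\prod_{0<\mu<1}\mathsf H\langle\mu\rangle.$$
Applying $\Theta\iota$ gives $\Theta(\mathsf P\mathsf H)=\mathsf P\cdot\Theta\iota\Xi$. So $\Theta\iota\Xi=\Xi^{-1}$.

Both sides are products in increasing order of slope. Comparing factors gives $\iota(\mathsf H\langle\mu\rangle)=(\iota\mathsf H)\langle-\mu\rangle$ for $0<\mu<1$. This is the second identity on the generators $h_r$. It is trivial for $\mu=0$, and extends to all $\mu$ because $\iota\nabla=\nabla^{-1}\iota$. ∎

## 6. Random curves

Let $(S,y)$ have residue field $k$. Choose $f\in S$ by Haar measure, conditioned on $S/(f,y)$ having length $n$. Let $\mathbb P_n$ be the law of the ideal $(f)$.

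**Lemma 7.** *Condition on the Newton polygon of $f$ and on its edge divisors $\sum n_PP$. Then the strict transforms of $f$ in the germs $(S_P,y')$, over all edges and points, are independent with laws $\mathbb P_{n_P}$.*

*Proof.* We first give a criterion. Let $(\mathcal S,y)$ be a finite product of surface germs, let $f_0$ be prime to $y$, and put $T=\mathcal S/(y,f_0)$. If $f\equiv f_0\bmod y$ and $i\ge1$, the principal ideals modulo $y^{i+1}$ that lift $(f)\bmod y^i$ are the ideals $(f+y^ig)$. They are indexed bijectively by $g\in T$. Thus the principal ideals lifting $(f_0)\bmod y$ are the ends of a rooted tree in which every vertex has $|T|$ children.

Let $I\subset y\mathcal S$ be a compact additive subgroup such that $y^{-i}I\cap\mathcal S$ surjects onto $T$ for every $i\ge1$. Conditioning on cosets of $I\cap y^i\mathcal S$ shows that a Haar element of $f_0+I$ defines a uniform end. This law is independent of $I$. The choice $I=y\mathcal S$ identifies it with a product of laws $\mathbb P_j$.

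Now blow up the maximal ideal $\mathfrak m$ of $S$. Condition a Haar element $f$ on its leading form, of degree $e$. Apply the criterion to the germs at its tangent directions, with $y$ a local equation of the exceptional line and $I=y^{-e}\mathfrak m^{e+1}$. The hypothesis holds because binary forms of degree $e+i$ surject onto the functions on any subscheme of $\mathbb P^1$ of length $e$. So the germs of the strict transform are independent Haar curves, each conditioned on its intersection number with the exceptional line.

This statement iterates along any finite sequence of point blow-ups. We condition on the local intersection numbers with all exceptional components, and these determine the corresponding numbers at earlier stages. Choose a sequence of toric blow-ups that produces all the slopes of the polygon. Prescribing the polygon and edge divisors is then the same as prescribing these intersection numbers. ∎

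Put $\psi_dU=U^d$. Every $G\in1+U\mathcal R[[U]]$ is uniquely of the form $\exp\sum_d\psi_d(g)/d$ with $g\in U\mathcal R[[U]]$. For $c\in\mathbb Q(z)$, define
$$G^{[c]}=\exp\sum_d\psi_d(cg)/d.$$
Taking logarithms shows that $\prod_P\psi_{\deg P}G$ equals $G^{[q-1]}$, $G^{[q]}$ or $G^{[q+1]}$ when $P$ runs over the closed points of $\mathbb G_m$, $\mathbb A^1$ or $\mathbb P^1$, respectively.

Let $\operatorname{ev}$ send $\sum a_n(W)U^n$ to $\sum a_n(z)U^n$. In degree $n$ it turns $\Theta$ into $\theta=s^{\binom n2}z^n\nabla$. Consider the following equation for $B=\sum B_nU^n$:
$$B=1+h_1w_{1,1}U+\cdots,\qquad B=\operatorname{ev}\Pi,\qquad \Pi=\prod_{\mu>0}B^{[q-1]}\langle\mu\rangle .\tag{9}$$

By (8), $\Pi=\Theta(\Pi)\prod_{0<\mu\le1}B^{[q-1]}\langle\mu\rangle$. So each coefficient of $\Pi$ is rational in $W$, with denominator a product of factors $1-s^iz^jW^l$, where $i,j\ge0$ and $l\ge1$. Evaluation at $W=z$ is therefore legitimate.

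Equation (9) holds in degree $1$. In degree $n\ge2$ it reads
$$B_n=(q-1)\theta(1-\theta)^{-1}B_n+(\text{terms involving }B_1,\dots,B_{n-1}).$$
Since $1-q\theta$ is invertible, there is a unique solution. Its coefficients are regular for $0<z<1$ and $0\le t\le1$, and the series in (9) converge there.

For a curve, put $w=\prod w_{e_i,d_i}$, where $e_i$ is the valuation of $y$ on the $i$th branch and $d_i$ is its residue degree. Put $w=0$ if $f$ is not squarefree.

**Proposition 8.** *For every surface germ with residue field $\mathbb F_q$ and every $0\le t\le1$, the expectation of $t^\delta\Phi\,w$ under $\mathbb P_n$ is $B_n$.*

*Proof.* Call this expectation $B_n(S)$. We induct on $n$, for all $S,q,t$ at once. The case $n=1$ is immediate.

Almost surely $x\nmid f$. Fix a polygon of width $n$ and height $m$, with decreasing slopes $\mu_i=a_i/b_i$ and edges $(n_i,m_i)=(b_ir_i,a_ir_i)$. Put
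$$\Delta=\sum_i\Delta_{\mu_i,r_i}+\sum_{i<j}n_im_j .$$
Given the digit $c_{n0}$, prescribing this polygon and its edge divisors fixes exactly the digits $c_{ij}$ with $j\ge1$ that lie on or below the polygon. There are $\Delta+m$ of them, so the event has probability $z^{\Delta+m}$.

The factors of $f$ belonging to edges $i<j$ have intersection number $n_im_j$. By (4), $\delta$ is therefore $\Delta$ plus the sum of the $\delta$-invariants of the strict transforms. The resulting weight is
$$s^\Delta z^m=\operatorname{ev}\Big(\prod_ic_{\mu_i}^{r_i}\Big)\Big/U^n.$$
Lemma 1, Propositions 2 and 5, and Lemma 7 now show that $B_n(S)$ satisfies the degree $n$ part of (9), with the expectations for the germs $S_P$ on the right.

Degree $n$ expectations occur on the right only for a single edge of integer slope $a$, with divisor $nP$ and $P\in k^\times$. By induction, the difference $D(S)=B_n(S)-B_n$ satisfies
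$$D(S)=\sum_{a\ge1}\sum_{P\in k^\times}\theta^aD(S_{a,P}).$$

Use the maximum norm in an eigenbasis of $\nabla$, whose eigenvalues are nonnegative powers of $z$. For fixed $n$ and $q$, the function $\Phi$ is bounded uniformly in $S$ and $f$. Indeed, by Theorem A for curves and Lemma 6, each branch is computed by boundedly many operators from a finite set, separated by nonnegative powers of $\nabla$. Thus all the sums above converge absolutely, and $\sup_S\|D(S)\|$ is finite.

For $n\ge2$ we have $\|\theta\|\le z^3$. Hence
$$\sup\|D\|\le\frac{q-1}{q^3-1}\sup\|D\|,$$
and $D=0$. ∎

## 7. The functional equation

**Theorem 9.** *The solution of (9) satisfies $\iota B=B^{[q]}$.*

*Proof.* Put $G=B^{[q-1]}$, $\Pi^+=\Pi G$ and $\Xi=\prod_{0<\mu<1}G\langle\mu\rangle$. Then $\operatorname{ev}\Pi^+=B^{[q]}$ and
$$\Pi=\Theta(\Pi^+)\,\Xi.\tag{10}$$
The involution $\iota$ commutes with $\operatorname{ev}$ and with every $\psi_d$. It suffices to prove $\iota\Pi=\Pi^+$. Suppose this holds in degrees below $n$, and let $\eta$ be the degree $n$ term of $\iota\Pi-\Pi^+$.

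Since $G=\Pi^{-1}\Pi^+$, we have $\iota G=G^{-1}$ in degrees below $n$. Through degree $n$, the series $\Xi$ involves only the $G_r$ with $r\le n/2$. So (8) gives $\Theta\iota\Xi=\Xi^{-1}$ through degree $n$. Applying $\Theta\iota$ to (10) yields $\iota\Pi^+=\Theta(\iota\Pi)\Xi$ through degree $n$. Subtracting (10), we get
$$-\iota\eta=\Theta\eta.\tag{11}$$

Let $\eta_0=\operatorname{ev}\eta$. Through degree $n$ we have $\iota B=B^{[q]}+\eta_0$, and therefore
$$\iota(B^{[q]})=(\iota B)^{[z]}=B+z\eta_0.$$
This says $-\iota\eta_0=z\eta_0$. By (11), $\theta\eta_0=z\eta_0$, which forces $\eta_0=0$ when $n\ge2$. For $n=1$ the same conclusion follows from $\iota(h_1w_{1,1}U)=qh_1w_{1,1}U$.

It follows that $\iota G=(\iota B)^{[z-1]}=G^{-1}$ through degree $n$. Hence $\iota\Pi^+-\Pi=(\iota\Pi-\Pi^+)G^{-1}$ through degree $n$, that is, $-\iota\eta=\eta$. By (11), $\eta$ is fixed by $\Theta$. In degree $n$, the operator $1-\Theta=1-s^{\binom n2}W^n\nabla$ is invertible. So $\eta=0$. ∎

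**Proof of Theorem B.** Let $\mathsf a_\sigma,\mathsf b_\sigma,\mathsf r_\sigma$ be the expectations of $1_\sigma t^\delta\Phi/\epsilon$ in the models defining $\alpha_\sigma,\beta_\sigma,\rho_\sigma$. Put $\mathsf v_\sigma=\epsilon\,U^n\prod w_{e_i,d_i}$.

Condition on the reduction of the polynomial modulo $\pi$. The criterion in the proof of Lemma 7 shows that its germs are independent, with laws $\mathbb P_j$. By Proposition 8,
$$B=\sum_\sigma\mathsf b_\sigma\mathsf v_\sigma,\qquad B^{[q]}=\sum_\sigma q^n\mathsf a_\sigma\mathsf v_\sigma,\qquad B^{[q+1]}=\sum_\sigma(1+q+\dots+q^n)\,\mathsf r_\sigma\mathsf v_\sigma .$$
So all three expectations have coefficients that are universal rational functions of $(q,t)$.

We have $\iota\mathsf v_\sigma=q^nt^{-\kappa}\mathsf v_\sigma$. Theorem 9 also shows that $B^{[q+1]}=B\cdot\iota B$ is fixed by $\iota$. Therefore
$$\iota\mathsf b_\sigma=t^\kappa\mathsf a_\sigma,\qquad\iota\mathsf r_\sigma=t^\kappa\mathsf r_\sigma.\tag{12}$$

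It remains to specialize. Write $[1]$, $[-z]$ and $[1-z]$ for the substitutions $p_j\mapsto1$, $p_j\mapsto-z^j$ and $p_j\mapsto1-z^j$. Let a bar denote inversion of $q$ and $t$. The definition of $\iota$ gives
$$(\iota\mathsf b)[1-z]=\overline{\mathsf b[1-z]},\qquad(\iota\mathsf b)[1]=\overline{\mathsf b[-z]}.$$
Splitting a chain at one submodule gives
$$H(T)[X+X']=\sum_{T'\subset T}H(T')[X]\,H(T/T')[X'].$$
Since $H(T)[1]=1$, it follows that $H(T)[-z]$ is $z^{\dim T}$ times the Möbius function of the submodule lattice of $T$. By Möbius inversion, $H(T)[1-z]$ is the proportion of elements that generate $T$.

*Polynomials.* Under $[1-z]$, only the lattices $M=Rv$ with $v\in\mathcal O_E^\times$ contribute to (1). Each has volume $z^\delta$ in $\mathcal O_E$, and their sets of generators partition $\mathcal O_E^\times$. Hence $\Phi[1-z]=\operatorname{vol}\mathcal O_E^\times=\epsilon$. So $\mathsf a_\sigma,\mathsf b_\sigma,\mathsf r_\sigma$ specialize to $\alpha_\sigma,\beta_\sigma,\rho_\sigma$, and (12) gives their functional equations.

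*Matrices.* By Lemma 4, $m_\sigma=C_n\,\mathsf a_\sigma[1]$. This proves rationality.

If $A\bmod\pi$ is nilpotent, the Möbius function above vanishes unless $A\equiv0$, in which case it is $(-1)^nq^{\binom n2}$. Multiplying a matrix by $\pi$ preserves its splitting type and adds $\binom n2$ to $\delta$. So Lemma 4 gives
$$\mathsf b_\sigma[-z]=(-1)^nq^{\binom n2-n^2}\,t^{\binom n2}\,\frac{m_\sigma}{C_n}=t^{\binom n2}\frac{m_\sigma}{\overline{C_n}}.$$
Specializing the first identity of (12) at $[1]$, we obtain
$$t^{-\binom n2}\,\overline{m_\sigma}/C_n=t^\kappa m_\sigma/C_n.$$
This is the functional equation for matrices. ∎
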